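# The directed landscape and local stationarity in last passage percolation with non-solvable weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider last passage percolation on $\mathbb Z^2$ with i.i.d. weights from an infinite-dimensional class of laws. The class contains all finite mixtures of exponentials and all finite sums of independent exponentials with distinct rates. With no assumption on the limit shape, and in every direction, we show that

1) the rescaled passage times converge to the directed landscape, so that they have Tracy–Widom fluctuations and variance $n^{2/3+o(1)}$;

2) local stationarity holds up to the transversal scale $n^{2/3+o(1)}$;

3) the Busemann function converges to Brownian motion.

Exact formulas enter only in the last step, where the limit is identified.

## 1. Introduction

In last passage percolation (LPP) one places i.i.d. weights on $\mathbb Z^2$ and maximizes their sum over up-right paths. The KPZ universality conjecture says that passage times over distance $n$ fluctuate on the scale $n^{1/3}$, that geodesics wander on the scale $n^{2/3}$, and that the scaling limit does not depend on the weights. For exponential and geometric weights, Johansson [J] found the Tracy–Widom limit. The full limit, the directed landscape, was constructed by Dauvergne, Ortmann and Virág [DOV], and convergence to it for those weights is in [DV].

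Balázs, Busani and Seppäläinen [BBS] proved that exponential LPP is *locally stationary*: within distance $\delta n^{2/3}$ of an endpoint, the increments of passage times coincide with those of a Busemann function with high probability. They applied this to the Airy$_2$ process and to geodesics, and Busani and Ferrari [BF] carried it further. These arguments start from the explicit law of the Busemann functions.

For other weights that law is unknown. Busemann functions were constructed in [GRS]. Following OpenAI's work on the first-passage limit shape [O], Janjigian, Rassoul-Agha and Seppäläinen proved that the LPP shape function is differentiable [JRS1] and described the semi-infinite geodesics [JRS2]. These results do not determine the fluctuations. Limit laws for non-solvable models have appeared in regimes that degenerate to a solvable model, such as thin rectangles [BS, BM] and perturbations of TASEP [QS].

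This paper proves the conjecture in every direction, for a class of fixed weight laws that need not be close to a solvable one. The proof has three steps.

1. We view a row of the lattice as a queue and insert one customer. Green's formula gives an exact identity whose error term sits at the point where two geodesics branch. It implies diffusive bounds on height profiles, and then tightness.
2. We show that the environment at a branch point decouples from the large-scale picture. The identity then becomes Stein's equation, so every scaling limit preserves Brownian motion.
3. Brownian invariance forces the shape function to be asymptotically quadratic, and lets us compare the limit with the KPZ fixed point.

Several ideas are borrowed. Gu and Quastel [GQ] derived Brownian invariance for the KPZ equation from Stein's equation. A different Green's formula for LPP appears in [JRS2]. Step 2 follows the pattern of ratio limit theorems in percolation [K, GPS], and uses independence across scales as in [GM]. Our use of Ehrhard's inequality follows [PV], and Lemma 3.2 is in the spirit of [NP, BC]. Step 3 combines a Lindeberg exchange, as in [DZ], with the reflection of Karlin and McGregor [KM].

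**Some general notation and terminology.** Constants $c,C$ may change from line to line. We write $\|X\|=\inf\{a:\mathbb Ee^{|X|/a}\le2\}$, $\nabla_\delta f(\theta)=f(\theta+\delta)+f(\theta-\delta)-2f(\theta)$, and $\tau h(x)=h(x-1)$. When $\epsilon\to0$, *whp* means with probability tending to one, and *negligible* means $O(\epsilon^l)$ for every $l$. Integer parts are omitted.

## 2. Main results

Let $\{\omega_v\}_{v\in\mathbb Z^2}$ be i.i.d. and nonnegative, with density $\mu$, tail $\bar\mu(x)=\mathbb P(\omega_v>x)$ and mean $m$. We assume the following throughout.

**(A1)** For some $\lambda>0$, $\mu(x)\le Ce^{-\lambda x}$ for all $x$, and $\mu(x)\ge ce^{-\lambda x}$ for all $x\ge x_0$.

**(A2)** $\omega_v=\varphi(\xi_v)$, where the $\xi_v$ are standard Gaussian and $\varphi$ is convex and increasing.

By Ehrhard's inequality [E], a convex function of a Gaussian vector that has a density satisfies (A2) in law. So the assumptions cover sums of independent exponentials with distinct rates, maxima of i.i.d. exponentials, and an exponential plus an independent $|\xi|$. They also cover finite mixtures of exponentials, which are increasing convex functions of one exponential.

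Let $G_{u,v}$ be the maximal weight of an up-right path from $u$ to $v$. Put $G(z,r;x,t)=G_{(z,r+1),(x,t)}$ and $\mathfrak g(s)=\lim n^{-1}G_{0,(sn,n)}$. Fix **any** $s\in(0,\infty)$. Let $\theta_0=\mathfrak g'(s)$, which exists by [JRS1].

**Theorem 2.1.** *There are $a_n=n^{1/3+o(1)}$ and $b_n\asymp a_n^2$ such that*
$$a_n^{-1}\Big[G(srn+zb_n,\,rn;\ stn+xb_n,\,tn)-(t-r)n\,\mathfrak g(s)-\theta_0(x-z)b_n\Big]$$
*converges in law to the directed landscape, uniformly on compact subsets of $\{(z,r;x,t):r<t\}$.*

**Corollary 2.2.** *The variable $a_n^{-1}(G_{0,(sn,n)}-n\mathfrak g(s))$ converges, with all moments, to the GUE Tracy–Widom law. In particular $\operatorname{Var}G_{0,(sn,n)}=n^{2/3+o(1)}$.*

Curvature of the shape function is a conclusion of the proof.

**Theorem 2.3.** *As $\delta\to0$, $\ \mathfrak g(s)+\theta_0\delta-\mathfrak g(s+\delta)=|\delta|^{2+o(1)}$.*

Almost surely the Busemann function $B(u,u')=\lim(G_{u,v_n}-G_{u',v_n})$ exists along every sequence $v_n$ with direction $(s,1)$ [JRS2, Theorem 3.4]. The next result extends the local stationarity and stabilization of [BBS] to our weights.

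**Theorem 2.4.** *Let $v_n=(sn,n)$. Then*
$$\lim_{\delta\to0}\liminf_{n\to\infty}\mathbb P\big(G_{u,v_n}-G_{u',v_n}=B(u,u')\text{ for all }u,u'\in[0,\delta b_n]^2\big)=1 .$$
*On this event the geodesics to $v_n$ agree with the infinite geodesics in the interior of the box. Moreover $a_n^{-1}(B(0,xb_ne_1)-\theta_0xb_n)$ converges to two-sided Brownian motion of variance $2$.*

We do not prove that $a_n/n^{1/3}$ converges, and we obtain no rates. Laws outside (A1)–(A2), such as bounded ones, are not covered.

## 3. Preliminaries

Adding a constant to the weights changes none of the results. Since $\bar\mu(x)\asymp e^{-\lambda x}$, we add a large one and assume from now on that
$$\kappa(b_1,b_2):=\bar\mu(b_1)\bar\mu(b_2)-\bar\mu(b_1+b_2)\ge0\qquad(b_1,b_2\ge0).\tag{3.1}$$

**Profiles.** We regard the row index as time. The position of a path at time $t$ is the column in which it leaves row $t$. A profile $h_0:\mathbb Z\to\mathbb R$ evolves by
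$$h_t(x)=\max_{z\le x}\{h_0(z)+G(z,0;x,t)\}=\omega_{x,t}+h_t(x-1)\vee h_{t-1}(x).$$
The *value* of a path is its weight plus $h_0(z)$. The maximizing path is the *geodesic*, and its starting position $Z_x$ is its *root*. Two geodesics that share a vertex agree before it. We then say that they *coalesce*, and call their last common vertex the *branch point*.

For $\theta>m$, the *flat profile* $h^\theta_t$ starts from $h_0(z)=\theta z$. The mean $V_n(\theta)=\mathbb Eh_n^\theta(0)$ is convex in $\theta$ and superadditive in $n$. Hence $V_n\le nv$, where
$$v(\theta)=\lim V_n(\theta)/n=\sup_{s'}\{\mathfrak g(s')-\theta s'\}.$$
We have $\theta_0>m$ by [M], and $-s$ is a subgradient of $v$ at $\theta_0$. Rotation by $180^\circ$ gives a *backward* version of every statement.

**Order on geodesics.** Geodesics with ordered endpoints are ordered. By the Crossing Lemma [BBS, Appendix B], $G(z,r;x',t)-G(z,r;x,t)$ is nondecreasing in $z$ when $x<x'$. If the difference of two profiles is monotone, it stays monotone.

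**Convexity.** A *low event* is an intersection of upper bounds on weights of paths. It is decreasing, so Harris' inequality applies to it. By (A2) it is also convex in $(\xi_v)$.

**Lemma 3.1.** *Let $X(\theta)$ be a maximum over paths of the weight plus an affine function of $\theta$.*

*(a) If $\mathcal U$ is a low event, then $u\mapsto\mathbb P(\mathcal U,X(\theta)\le u)$ is log-concave. This also holds conditionally on some of the weights.*

*(b) Suppose a sequence of such families converges in law for each $\theta\in\mathbb R$. Then either every limit is constant, or every limit is unbounded above.*

*Proof.* Part (a) is Prékopa's theorem [P]. By Ehrhard's inequality, the $\mathbb P(\xi\le z)$-quantile of $X(\theta)$ is jointly convex in $(\theta,z)$, and this passes to the limit. A finite convex function on $\mathbb R^2$ that is constant on one line is constant on all parallel lines. A nonconstant increasing convex function is unbounded. ∎

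By a Peierls count there is $C_0$ with the following property. With probability tending to one as $l_0\to\infty$, every path ending at a given vertex has, for each $l\ge l_0$, at least half of its last $l$ sites satisfying $\xi_v\ge-C_0$.

**Lemma 3.2.** *Let $M$ be the median of $h_n^\theta(0)$ and $\pi$ the geodesic. Let $a_v\ge0$ with $\sum a_v^2\le1$. If $\sum_{v\in\pi}a_v\mathbf 1\{\xi_v\ge-C_0\}\ge A$ with probability at least $0.99$, then $\mathbb P(h_n^\theta(0)>M+cA)\ge1/10$.*

*Proof.* On that event, replacing $\xi$ by $\xi+a$ raises $h_n^\theta(0)$ by at least $cA$. After the shift the probability in question is therefore at least $0.49$. Apply the Cameron–Martin formula. ∎

## 4. Height profiles

### 4.1. The insertion identity

For nondecreasing $h$, let $\mathcal I(h)$ be the curve of profiles from $\tau h$ to $h$ that raises the coordinates one at a time, from left to right. At parameter $\sigma\in\mathbb R$, its $x$-th coordinate is the median of $h(x-1),\sigma,h(x)$.

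A *dislocation at $(z,t)$* modifies the model in two ways.

- In row $t$, the input $h_{t-1}(x)$ is replaced by $h_{t-1}(x-1)$ for $x>z$. This amounts to changing the edges between rows $t-1$ and $t$.
- The pair $(\omega_{z,t},\omega_{z+1,t})$ is given the finite measure $\kappa(b_1,b_2)\,db_1db_2$.

Restrict this measure to the event that the geodesics to $(x,n)$ and $(y,n)$ have branch point $(z,t)$, and sum over $z\in\mathbb Z$ and $1\le t\le n$. Call the resulting positive measure $\mathbb Q_{x,y}$.

**Proposition 4.1.** *Let $h_0$ have increments in a compact subset of $(m,\infty)$. Let $F=h_n(x)$ and $\Phi=\phi(h_n(y_1),\dots,h_n(y_l))$, where $\phi$ is $C^1$ with derivatives of polynomial growth. Regard $F$ and $\Phi$ as functions of the profile at time $t$, and put $J_t=\int_{\mathcal I(h_t)}\Phi\,dF$. Then*
$$\mathbb EJ_n-\mathbb EJ_0=-\sum_i\operatorname{sgn}(y_i-x)\,\mathbb Q_{x,y_i}(\partial_i\phi).\tag{4.1}$$
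*More precisely, given all rows other than $t$, the mean of $J_t-J_{t-1}$ is the contribution of the dislocations in row $t$.*

The proof is in Appendix A. In the rest of this section, slopes lie in a fixed compact subset of $(m,\infty)$.

**Lemma 4.2.** *For $y\ge0$ and $u<1/\theta$, $\ \mathbb Ee^{u(h_n^\theta(y)-h_n^\theta(0))}\le(1-u\theta)^{-y}$. Consequently, for $0<\delta\le1$,*
$$\Big\|\sup_y\big(|h_n^\theta(y)-h_n^\theta(0)-\theta y|-\delta|y|\big)\Big\|\le C/\delta.\tag{4.2}$$

*Proof.* Put $S_y=h_n^\theta(y)-h_n^\theta(0)$. Take $F=h_n(y)$ and $\Phi=\phi(S_y)$ with $\phi$ increasing. The right side of (4.1) is then nonpositive. Along $\mathcal I(h_0)$, the value $F$ increases by $\theta$, and by monotonicity $S_y$ never exceeds its final value. Hence
$$\mathbb E\int_{S_{y-1}}^{S_y}\phi\le\theta\,\mathbb E\phi(S_y).$$
Take $\phi(x)=ue^{ux}$ for $u<0$, take monomials for $u>0$, and use induction on $y$. Chaining on blocks of length $\delta^{-2}$ and a union bound over the blocks give (4.2). ∎

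Let $\mathrm{co}_n(y)$ be the probability that the flat geodesics to $(0,n)$ and $(y,n)$ coalesce. If they do not coalesce they are disjoint, so the BK inequality gives, with $M$ the median,
$$\mathbb P(h_n^\theta(0)>M+u)\le2\,\mathbb P(S_y-\theta y<-u)+2\,\mathrm{co}_n(y).\tag{4.3}$$

**Lemma 4.3.** *For $y\ge2$ and $n\ge n_0(y)$, $\ \operatorname{Var}S_y\ge cy$.*

*Proof.* By Lemma A.2 it suffices to show that $\mathrm{co}_n(y)\ge c$. Apply Lemma 3.2 with $a_v=c/(l\sqrt{\log n})$ at distance $1\le l\le n$ from $(0,n)$. Then $A\asymp\sqrt{\log n}$. So for fixed $u$, the left side of (4.3) is eventually at least $1/10$. Take $u=C\sqrt y$. ∎

### 4.2. Upper bound on the fluctuations

**Proposition 4.4.** $\|h_n^\theta(0)-nv(\theta)\|\le C\big(\epsilon^{-1}+n\nabla_\epsilon v(\theta)\big)$ *for all $n$ and all small $\epsilon$.*

*Proof.* Fix $n$, write $V=V_n$, and put $S(\theta)=\|h_n^\theta(0)-V(\theta)\|$. This is locally bounded in $\theta$. The root satisfies $\pm\delta Z_0\le h_n^{\theta\pm\delta}(0)-h_n^\theta(0)$. With $z_0=(V(\theta+\delta)-V(\theta-\delta))/2\delta$, we get
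$$\|Z_0-z_0\|\le W:=1+C\delta^{-1}\big(\nabla_\delta V(\theta)+S(\theta)+S(\theta+\delta)+S(\theta-\delta)\big).$$
Coalescing geodesics have the same root, so $\mathrm{co}_n(y)\le4e^{-y/2W}$. Now (4.3) with $y=u\sqrt W$ bounds the upper tail by $Ce^{-cu/\sqrt W}$. Lemma 3.1(a) gives the same bound for the lower tail. Thus $S(\theta)^2\le CW$, and so
$$S(\theta)\le\tfrac14\max_\pm S(\theta\pm\delta)+\nabla_\delta V(\theta)+C/\delta .$$
Iterating with $\delta,\delta/2,\delta/4,\dots$ gives $S(\theta)\le C/\delta+C\nabla_{4\delta}V(\theta)$.

To bound the mean, apply (4.2) around $z_0$ to the profile at a time $l$, and evolve it for $n$ more rows:
$$V_{l+n}(\theta)-V_l(\theta)\le\frac C\delta+\mathbb E\max_\pm\big(h_n^{\theta\pm\delta}(0)\mp\delta z_0\big)\le V(\theta)+\frac C\delta+C\nabla_{8\delta}V(\theta).$$
As $l$ is arbitrary, $d=nv(\theta)-V(\theta)$ is at most $C/\delta+C\nabla_{8\delta}V(\theta)$. By convexity and $V\le nv$,
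$$\nabla_{8\delta}V(\theta)\le(8\delta/\epsilon)\big(n\nabla_\epsilon v(\theta)+2d\big).$$
Take $\delta$ to be a small multiple of $\epsilon$. ∎

Put $D(\epsilon)=\nabla_\epsilon v(\theta_0)$ for $\epsilon\le\epsilon_0$, where $\epsilon_0$ is small and fixed. The ratio $D(\epsilon)/\epsilon$ is nondecreasing.

**Lemma 4.5.** $D(\epsilon)\ge\epsilon^{10}$ *for small $\epsilon$.*

*Proof.* Otherwise take $n=\epsilon^{-10}$. Over at most $n$ rows, the flat profiles of slopes $\theta_0$ and $\theta_0\pm\epsilon/2$ then fluctuate by $O(1/\epsilon)$. So whp a path that strays a distance $d$ from the line of direction $(s,1)$ loses at least $\epsilon d/2-C\epsilon^{-1}\log(n+d)$. The geodesic therefore stays in a tube of width $\epsilon^{-3}$. Lemma 3.2, with $a_v=c\epsilon^{13/2}$ on the tube, gives fluctuations of order at least $\epsilon^{-7/2}$. This is a contradiction. ∎

## 5. Tightness

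Put $n_\epsilon=1/(\epsilon D(\epsilon))$. We measure *in units $\epsilon$* as follows.

- The point $(x,t)$ stands for $(\epsilon^{-2}x+stn_\epsilon,\ tn_\epsilon)$.
- The slope $\theta$ stands for $\theta_0+\epsilon\theta$.
- From the weight of a path we subtract $\theta_0$ per horizontal step and $v(\theta_0)$ per row, and then multiply by $\epsilon$.

Write $\mathcal L$ and $\mathsf h$ for passage times and profiles in these units, and put
$$\mathsf v(\theta)=\big(v(\theta_0+\epsilon\theta)-v(\theta_0)+s\epsilon\theta\big)/D(\epsilon).$$
Then $\mathsf v\ge0$, $\mathsf v(0)=0$ and $\mathsf v(1)+\mathsf v(-1)=1$. Proposition 4.4 reads
$$\|\mathsf h^\theta_t(0)-t\mathsf v(\theta)\|\le C\big(K^{-1}+t\nabla_K\mathsf v(\theta)\big).\tag{5.1}$$

Call $\epsilon$ *$p$-tame* if $D(2^j\epsilon)\le2^{pj}D(\epsilon)$ whenever $j\ge0$ and $2^j\epsilon\le\epsilon_0$. Until Section 9, $\epsilon\to0$ through $p$-tame values, and we pass to subsequences freely. In particular $\mathsf v$ converges, and we use the same letter for its limit. Since the sequence is arbitrary, the bounds we obtain are uniform over small $p$-tame $\epsilon$.

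**Lemma 5.1.** *Let $p'\ge2p$. For small $\epsilon$, at most $2pJ/p'$ of the scales $2^j\epsilon$ with $j\le J$ fail to be $p'$-tame.*

*Proof.* Each bad $j$ begins an interval $[j,j')$ over which $\log_2D(2^{\,\cdot}\epsilon)$ grows by more than $p'(j'-j)$. Tameness of $\epsilon$ forces $j'\le2J$. Cover the bad indices greedily by disjoint intervals of this kind. The total growth is at most $2pJ$. ∎

For a path, write $x$ for its final position and $d$ for its largest distance from $x$.

**Lemma 5.2.** *Let $\alpha=1/(p+2)$. Consider a strip of small duration $t$. For $u\ge1$ put $K=t^{-\alpha}$ and $\ell(x)=C(u+\log K+\log(2+|x|))/K$. With probability at least $1-e^{-u}$:*

*(i) every path in the strip has weight at most $\ell(x)-Kd/2$;*

*(ii) in every substrip, every $x$ is the endpoint of a crossing of weight at least $-\ell(x)$.*

*Proof.* For dyadic substrips of duration $t_i=2^{-i}t$, put $K_i=t_i^{-\alpha}$. Since $n_\epsilon\le C\epsilon^{-p-1}$, we have $K_i\epsilon\to0$ down to a single row. By tameness, (5.1) and (4.2), the flat profiles of slopes $0,\pm K_i$ across such a substrip are within $O(1/K_i)$ of linear. This holds with exponential tails, uniformly on intervals of length $K_i^{-2}$. Take a union bound.

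The slopes $\pm K_i$ give (i) for crossings of the substrip, with $d$ the distance between their ends, and slope $0$ gives (ii). Every time interval is a union of at most two substrips of each generation. Sum the bounds, splitting a path at the time of its largest distance. ∎

Call a strip *$\rho$-quiet* if (i) and (ii) hold with $\ell(x)=\rho(1+|x|)$ and $K=2/\rho$. Composing thin strips shows that for each $K$, all paths in a bounded time interval satisfy
$$\text{weight}\le X_K+|x|/K-Kd,\qquad\text{with }X_K\text{ tight}.\tag{5.2}$$

**Proposition 5.3.** *(a) The limit of $\mathsf h_t^\theta(0)$ is unbounded above, for all $\theta$ and $t>0$.*

*(b) The limit $\mathsf v$ is strictly convex, and $\mathsf v'(\pm\infty)=\pm\infty$.*

*(c) $\mathcal L$ is tight, with continuous limits.*

*(d) For all $t,M,N$, the events $\{\mathcal L(0,0;0,t)\ge M\}$ and*
$$\{\mathcal L(z,0;x,t)\le-M-N|z|\ \text{ for all $z$ and all }|x|\le N\}$$
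*have probability bounded below.*

*Proof.* (a) Take $t=1$; other times are the same. If (a) fails, then by Lemma 3.1(b) the limit is deterministic for every $\theta$. Iterating in time, and using (5.1) with $K$ small, shows that it equals $\mathsf v(\theta)$.

Since $\mathsf v$ is not affine, there are arbitrarily close points of differentiability $\theta_1<\theta_2$ in $[-2,2]$ with $z_1=\mathsf v'(\theta_1)<z_2=\mathsf v'(\theta_2)$. The geodesic of slope $\theta_i$ has root $z_i+o(1)$ and weight $\mathsf v(\theta_i)-\theta_iz_i+o(1)$. Attach these two paths to the flat profile of slope $\theta_1$ at a very late time, and use the better one. By Lemmas 4.2 and 4.3, the mean height grows in one unit of time by at least
$$\mathsf v(\theta_1)+c\sqrt{z_2-z_1}-(\theta_2-\theta_1)(z_2-z_1)-o(1).$$
This exceeds the growth rate $\mathsf v(\theta_1)$, a contradiction.

(b) Suppose $\mathsf v$ is affine near $\theta$. By (5.1), the limit $X_T$ of $\mathsf h_T^\theta(0)-T\mathsf v(\theta)$ has $L^2$ norm at most $C$ for all $T$. Also $\mathbb EX_T\le0$.

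Follow the flat geodesic of the top $i$ unit strips down to its root. Let $A_i$ be the event that the centered flat value at this root, across the next unit strip, exceeds $M$. It is independent of the top $i$ strips, and has probability $q>0$ by (a). At the first $i$ for which $A_i$ occurs, continue along that path and then along a flat geodesic. The top part contributes at least $-\sum_iqC(1-q)^{i/2}\ge-2C$ in mean, and the bottom part at least $-C$. So $\liminf_T\mathbb EX_T\ge M-3C$, which is false for large $M$.

Thus every tame limit is strictly convex. If $\mathsf v'(\infty)<\infty$, then Lemma 5.1 and a diagonal argument, with $j\to\infty$, produce a tame limit that is linear on $(0,\infty)$. This is impossible. The same applies at $-\infty$.

(c) By (4.2) and Lemma 5.2, flat profiles satisfy Kolmogorov's criterion jointly in position, initial time and final time.

By (b) and polynomial growth, there are $K\to\infty$ with $\mathsf v(K)/K\to\infty$ and $\nabla_1\mathsf v(K)=o(\mathsf v(K))$. The root for slope $K$ is at least $(\mathsf h^K_t(0)-\mathsf h_t^0(0))/K$, so by (5.1) it lies far to the right. Negative slopes are similar. For fixed times, the Crossing Lemma now places the increments of $\mathcal L$ on a compact set between those of two flat profiles. Together with the backward statement, this gives tightness at fixed times.

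Attaching flat geodesics at both ends bounds $\mathcal L$ below on compact sets, uniformly in the times, and (5.2) bounds it above. Hence the comparison with flat profiles is uniform in the times. Continuity in time then follows from Lemma 5.2.

(d) Take a large $K=2^j$ with $K\epsilon$ being $4p$-tame. Its unit of time is $t_K=1/(K\nabla_K\mathsf v(0))$. Across a strip of duration comparable to $t_K$, the variable $K\mathsf h^0(0)$ has exponential tails and asymptotically nonpositive mean, and it is uniformly nondegenerate by (a). So it is below $-c$ with probability at least $c$.

By continuity and Harris' inequality, with positive probability $\mathsf h^0\le-c/2K$ on any given window, in each of about $t/t_K$ consecutive strips. Paths in the window then have weight at most $-ct\nabla_K\mathsf v(0)$, which tends to $-\infty$ with $K$. Paths leaving the window are handled by the low event (5.2). This proves the second claim. It also shows that the limit of $\mathcal L(0,0;0,t)$ is not constant, so the first claim follows from Lemma 3.1(b). ∎

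### Upper bound on the probability of a near tie

Fix initial and terminal profiles. Let $\pi$ be the path of largest value $F$, and let $S$ be a strip of fixed duration. Let $F^*$ be the best value among paths that avoid $\pi$ throughout $S$ and leave $S$ in $[-N,N]$.

**Lemma 5.4.** *Let $\mathcal U$ be a low event on which the forward profile at the bottom of $S$ and the backward profile at its top are at most $N(1+|\cdot|)$. Then for $\Delta\le1$,*
$$\mathbb P(\mathcal U,\ F\ge-N,\ F-F^*\le\Delta)\le C\Delta\,\mathbb P(\mathcal U).$$

*Proof.* Fix a path $\pi$, and fix its weights so that its value is at least $-N$. Let $\Psi(u)$ be the conditional probability that $\mathcal U$ holds, $\pi$ is optimal, and $F-F^*\ge u$. It is log-concave by Lemma 3.1(a).

Consider the event that the bound in Proposition 5.3(d) holds, with $M$ large, for all crossings of $S$ that avoid $\pi$. It is decreasing, has probability at least $c$, and on $\mathcal U$ it forces $F-F^*\ge1$. By Harris' inequality, $\Psi(1)\ge c\Psi(0)$. Hence $\Psi(\Delta)\ge c^\Delta\Psi(0)$. Integrate over the weights of $\pi$ and sum over $\pi$. ∎

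**Corollary 5.5.** *(a) Take a point source, or a tight initial profile of at most linear growth, and fix an endpoint. Whp every path whose value is within $o(1)$ of the optimum meets the geodesic during any given time interval.*

*(b) With probability tending to one as $\epsilon\to0$ and then $w\to0$, all geodesics across a given strip from $[-w,w]$ to $[-w,w]$ share a vertex.*

*Proof.* Part (a) follows from Lemma 5.4 and tightness. For (b), apply the lemma to the interval-to-interval problem. The two extreme geodesics are nearly optimal for it. So they meet its optimizer in the first and last thirds of the strip, and agree with it in between. ∎

## 6. Coalescence of geodesics

Let $L=\lfloor\log(1/\epsilon)\rfloor$ and
$$W(x)=\sqrt{L/\pi}\sum_{l=1}^{L^2}l^{-1}\big(\zeta_l\cos(lx/L)+\zeta_l'\sin(lx/L)\big),$$
with independent standard Gaussian coefficients. Its covariance $\varrho$ has a uniformly bounded derivative, with $\varrho'(0)=0$ and $\varrho'(x)\to-\frac12\operatorname{sgn}x$ locally uniformly off $0$. So $W-W(0)$ converges to standard Brownian motion. We discard the negligible event that some $\zeta_l^2+\zeta_l'^2$ exceeds $L^2$.

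A *problem* consists of an initial profile $\mathsf h_0(z)=\theta z+\sqrt{2\beta}\,(W(z)-W(0))$ with $\beta\ge0$, a final time $T$, and two lattice endpoints converging to $x<y$. Let $F_1,F_2$ be the two optimal values. Let $t_*$ be the time of the branch point, with $t_*=0$ if there is none. A *test function* is a bounded Lipschitz function of finitely many increments of $\mathsf h_T$.

We modify $\mathbb Q=\mathbb Q_{x,y}$ slightly. Before the dislocation is applied, the input of its row is shifted by $\tau^u$, where $u$ is uniform on $\{0,\dots,U-1\}$ and $U=\epsilon^{-1/4}$. By stationarity this does not change integrals of test functions.

**Proposition 6.1.** *Along a subsequence there is a constant $\chi$ such that, for every problem and every test function $\psi$,*
$$\mathbb Q(\psi)-\chi\,\mathbb E[\psi;\,t_*>0]\to0.\tag{6.1}$$
*Moreover, for every $\delta_\epsilon\to0$,*
$$\mathbb P\big(t_*\le\delta_\epsilon,\ |Z_x-Z_y|\le\delta_\epsilon\big)\to0.\tag{6.2}$$

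### 6.1. Upper bound on $\mathbb Q$

For a strip $I$, let $\mathcal F_I$ be generated by $\mathsf h_0$ and the weights outside $I$. Put $p_I=\mathbb P(t_*\in I\mid\mathcal F_I)$. Let $q_I$ be the density of $\mathbb Q(\,\cdot\,;t_*\in I)$ with respect to $\mathbb P$ on $\mathcal F_I$.

**Lemma 6.2.** *There is $C_*$, depending only on $\mu$ and $\theta_0$, such that the following hold.*

*(a) $\mathbb E(q_I-C_*)^+$ is negligible, uniformly in $I$.*

*(b) $\mathbb E(q_I-C_*p_I)^+\to0$ if the ends of $I$ lie in $(0,T]$ and are not atoms of the limit law of $t_*$. Once (6.2) is known, the end $0$ is also allowed.*

*(c) For each $\rho$, the $\mathbb Q$-mass of the event that some strip of duration at most $\delta$ is not $\rho$-quiet tends to $0$ as $\epsilon\to0$ and then $\delta\to0$.*

*Proof.* We use lattice units for (a) and (b). Let $\bar\Theta_t$ be the average over $u$ of the quantity $\Theta_t(\tau^uh_t)$ from Lemma A.1. That lemma, with translation invariance of the strip, gives
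$$q_{(r,t]}\le C\,\mathbb E[\bar\Theta_t-\bar\Theta_r\mid\mathcal F_{(r,t]}].$$
The differences $F_1(\tau^uh_t)-F_1(\tau^{u+1}h_t)$ telescope. By Lemma 4.2 and comparison with flat profiles, their average is $\theta_0+o(1)$ off a negligible event, and its moments are polynomially bounded. This proves (a).

For a profile between $\tau^Uh_t-a$ and $h_t$, the maximizing positions are nearly optimal for $h_t$. By Corollary 5.5, the corresponding paths meet the geodesics shortly before and shortly after time $t$. If $t_*>t+\delta$, they all pass through one later vertex, so $F_2-F_1$ is constant. If $t_*<t-\delta$, the maximizers for the two endpoints are strictly ordered, since otherwise the geodesics would agree at time $t-\delta$. By Lemma A.1,
$$\bar\Theta_t-(a\theta_0+a^2/2)\mathbf 1\{t_*\le t\}\to0\quad\text{in }L^1 .$$
At $t=0$, nearly optimal roots are within $o(1)$ of the true roots, so the same conclusion follows from (6.2). This proves (b).

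For (c), apply Lemma 5.2 with $u=3\log(1/|S|)$ to each dyadic strip $S$ with $|S|\le\delta$. By (a), the $\mathbb Q$-mass of failure in $S$ with the dislocation outside $S$ is at most $C|S|^3$, up to a negligible term. The sum over $S$ is $O(\delta^2)+o(1)$. The dislocated row is quiet off a negligible set, because $\theta_0>m$, $\kappa$ has exponential tails, and $\epsilon U\to0$. Now concatenate as in Lemma 5.2. ∎

Cut $[0,T]$ into thin strips, and let $\psi_I$ be the test function $\psi$ computed with the strip $I$ deleted. It is close to $\psi$ if $I$ is quiet and the profiles at the ends of $I$ obey the usual continuity and growth bounds. The latter conditions are $\mathcal F_I$-measurable, and under $\mathbb P$ they hold for all $I$ at once with probability near one. By Lemma 6.2, using (a) for the first strip,
$$\sum_I(\mathbb Q+\mathbb P)\big(|\psi-\psi_I|;\,t_*\in I\big)\to0\tag{6.3}$$
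as $\epsilon\to0$ and then the mesh tends to $0$. In particular $\mathbb Q(\psi)\le2C_*\mathbb E\psi+o(1)$ for $\psi\ge0$.

**Lemma 6.3.** *Let $\phi=\phi(\mathsf h_T(y_1),\dots,\mathsf h_T(y_l))$ be a test function with bounded second derivatives. Put $Y=\mathsf h_T(x_2)-\mathsf h_T(x_1)-\theta(x_2-x_1)$. Then, with each $y_i$ averaged over $U$ neighbouring sites,*
$$\mathbb E[Y\phi]=\sum_i\int_{x_1}^{x_2}\Big\{\mathbb E\big[\partial_i\phi\,\big(2\beta\varrho'(Z_x-Z_{y_i})+A_{x,y_i}\big)\big]-\operatorname{sgn}(y_i-x)\,\mathbb Q_{x,y_i}(\partial_i\phi)\Big\}dx+o(1).\tag{6.4}$$
*Here, in lattice units and with $h^\sigma$ the evolution of the point $\sigma$ of $\mathcal I(h_0)$,*
$$A_{x,y}=\theta_0^2\mathbf 1\{y>x\}+\int\big(h^\sigma_n(y)-h_n(y)\big)\,dh_n^\sigma(x).$$
*Consequently every subsequential limit satisfies*
$$|\mathbb E[Y\phi]|\le C(1+\beta)|x_2-x_1|\sum_i\mathbb E|\partial_i\phi|.\tag{6.5}$$

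*Proof.* Expand (4.1) in lattice units. Write $\dot h(x)=h_n(x)-h_n(x-1)$. Up to errors of order $\epsilon^2$ in mean,
$$J_n=\dot h(x)\phi-\epsilon\sum_{y_i>x}\dot h(x)\dot h(y_i)\,\partial_i\phi,$$
$$J_0=\big(F(h_0)-F(\tau h_0)\big)\phi+\epsilon\sum_i\partial_i\phi\int\big(h_n^\sigma(y_i)-h_n(y_i)\big)\,dh^\sigma_n(x).$$
Averaging $x$ and $y_i$ over blocks of $U$ sites replaces $\dot h(x)\dot h(y_i)$ by $\theta_0^2+o(1)$.

Next, $F(h_0)-F(\tau h_0)$ equals $\theta_0+\epsilon\theta$ plus the average of $\epsilon\sqrt{2\beta}\,W'(Z_x)$ along a translation of $W$ by one lattice step. Translation rotates the pairs $(\zeta_l,\zeta_l')$. Its generator is antisymmetric, so Gaussian integration by parts produces no second derivative of $F$, and
$$\mathbb E\big[\sqrt{2\beta}\,W'(Z_x)\phi\big]=2\beta\sum_i\mathbb E\big[\varrho'(Z_x-Z_{y_i})\partial_i\phi\big].$$
Multiply by $\epsilon$ and sum over $x$ to get (6.4). Since $A$ and $\varrho'$ are bounded, (6.5) follows. ∎

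### 6.2. Good scales

For each $j$, cut time into blocks whose number of rows is the largest power of two not exceeding $n_{2^j\epsilon}$. Use a common offset, so that the partitions are nested. Let $I_j$ be the block containing $t_*$.

Consider a block $I$ of level $j$ in units $2^j\epsilon$, with time rescaled so that $I=[0,1]$. Take an integer $z$ as spatial origin. Let $f$ be the profile at the bottom of $I$, and let $g_1,g_2$ be the passage times from its top to the two endpoints. Subtract constants so that all three vanish at the origin. Then $F_i=\max(f+\mathcal L+g_i)$, and $g_2-g_1$ is nondecreasing.

Fix an increasing function $N(\cdot)$ and a number $R_*$, and put $N=N(0)$. Call $(I,z)$ *good* if $f,g_1,g_2\le N(1+|x|)$ everywhere, and $g_1,g_2\ge-N(|x|)$ for $|x|\le R_*$. Let $\mathcal E(I,z)$ be the event that $(I,z)$ is good and

- $|F_1|,|F_2|\le N$;
- the profile at time $1-1/N$ is at most $N(1+|x|)$;
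- the two geodesics are disjoint during $[1-1/N,1]$, and lie in $[-N,N]$ at time $1$.

We use two settings. In the first, $\mathcal C=\{t_*>\delta\}$ for a fixed $\delta>0$, and the offset is uniformly random. In the second, $\mathcal C$ is the event in (6.2), and the offset is zero.

**Lemma 6.4.** *Given $\eta>0$ and two problems, there are $p'$ and $N(\cdot)$ with the following property. For every $R_*$, along a subsequence, there are arbitrarily large $j$ such that $2^j\epsilon$ is $p'$-tame and, in both problems,*
$$\limsup\mathbb P\Big(\mathcal C\setminus\bigcup_z\mathcal E(I_j,z)\Big)\le\eta.$$

*Proof.* Fix a large $J$, and work in a joint subsequential limit of the variables below. At the bottom time $t_J$ of $I_J$, the two geodesics have the same position. Let $z_*$ be the nearest point of $4^{-J}\mathbb Z$, and call $(I_J,z_*)$ the *cell*. Outside an event of probability $\eta/10$, the time $t_J$ is bounded away from $T$ and there are at most $C^J$ cells for each offset. So conditioning on $\mathcal C$ and the cell costs relative entropy at most $CJ$ on average. We show that at most scales this cost is bounded.

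*Profiles.* For a function $h$, put
$$Y_j=\sup_{|u|\le1}\big(2^j|h(z_*+u)-h(z_*)|-4^j|u|\big).$$
First let the cell be deterministic, and let $h$ satisfy (6.5) with its drift removed. For $u\in\mathbb R^J$ and any signs, put $\Xi(u)=\sum_j\pm2^j(h(z_*+4^{-j}u_j)-h(z_*))$. Then
$$\log\mathbb Ee^{\gamma(\Xi(u)-\Xi(u'))}\le C\gamma^2|u-u'|_1 .$$
To see this, remove the terms in the order $j=J,J-1,\dots$, using (6.5) for exponentials, to which it extends by truncation. The $j$-th term concerns an interval of length $4^{-j}|u_j-u'_j|$, and the remaining coefficients sum to $O(2^j)$.

Dudley's bound shows that $\Xi$ oscillates on a unit cube by at most $CJ$, plus a sub-Gaussian term of variance $CJ$. Summing over cubes and signs gives $\mathbb E\exp(c\sum_jY_j)\le C^J$. The entropy inequality now gives, for the actual cell,
$$\mathbb E\Big[\sum_{J/4\le j\le J}Y_j;\,\mathcal C\Big]\le CJ.$$
A fixed drift is harmless at these scales. The bound applies to the profile at time $t_J$. It also applies to the passage times from $t_J$ to the endpoints, because outside an event of probability $\eta/10$ their increments lie between those of two fixed backward flat profiles. Beyond distance $1$ we need only upper bounds, and (5.2) supplies them.

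*Strips.* Let $H_i$ be the conditional relative entropy of the weights in $I_i\setminus I_{i+1}$, where $I_{J+1}=\emptyset$. These sets are disjoint, so $\sum_i\mathbb EH_i\le CJ$.

Use units $2^j\epsilon$ centered at $z_*$, and let $i\ge j+5$. By (5.1) and (4.2), the forward and backward flat profiles of slopes $0,\pm8$ across each component of $I_i\setminus I_{i+1}$ are within $2^{j-i}(X_{ij}+|x|)$ of linear. Here $X_{ij}-C(i-j)$ has an exponential tail under $\mathbb P$. Its conditional mean is therefore at most $C(1+H_i)$. Hence $X_j=\sum_{i\ge j+5}2^{j-i}X_{ij}$ satisfies $\mathbb E[\sum_jX_j;\mathcal C]\le CJ$.

Suppose that $X_j$ and the three variables $Y_j$ are at most $A\ge1$. Concatenate the strips between $t_J$ and either end of $I_{j+5}$. A crossing with one endpoint $x$ and displacement $d$ has weight at most $A+|x|/8-7d$. Every $x$ is an endpoint of a crossing of weight at least $-2A-|x|/4$. Normalize the profiles at $(z_*,t_J)$. It follows that all profiles at the ends of $I_{j+5}$ are at most $C(A+|x|)$, and that the forward profile at the top is at least $-CA-2|x|$. A geodesic attains the latter by a path from near $z_*$, so its position is $O(A)$. The same holds at the bottom.

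*Choice of $j$.* Fix $l$ with $4^{-l}\ll\eta$. By Lemma 5.1 and averaging, there is a $p'$-tame $j\in[J/2,3J/4]$ such that, in both problems, the means of $X_i,Y_i,H_i$ for $|i-j|\le l+5$ are bounded independently of $J$.

Bounded relative entropy preserves tightness. So Proposition 5.3(c) and (5.2) hold in $I_{j-l}\setminus I_{j+l}$ as seen from the cell. Except with probability $\eta/10$, the random offset keeps $t_*$ away from the ends of $I_j$ and $I_{j-l}$. Crossing $I_{j-l}\setminus I_j$ from the positions of the geodesics bounds $f,g_1,g_2$ below on compact sets. Crossing $I_j\setminus I_{j+l}$ bounds the profile at time $1-1/N$ above. In the second setting, $t_*$ is at the bottom of every block, and $f$ is controlled directly by $Y_j$. ∎

From now on $2^j\epsilon$ is $p'$-tame and $(I,z)$ is good. Constants depend on $p'$ and $N(\cdot)$, but not on $j$. Put
$$\Delta=1\wedge\big[(g_2-g_1)(N)-(g_2-g_1)(-N)\big],\qquad\Pi=\mathbb P(F_1,F_2\le N\mid\mathcal F_I).$$
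If $\Delta<1$, then on $\mathcal E(I,z)$ the second geodesic is within $\Delta$ of optimal for the first endpoint. So Lemma 5.4 gives
$$\mathbb P(\mathcal E(I,z)\mid\mathcal F_I)\le C\Delta\Pi.\tag{6.6}$$
For $\Delta=1$ this bound is trivial.

### 6.3. Lower bound on the probability of decoupling

We now show that, with probability comparable to $\Delta\Pi$, the branch point is determined by a box whose contents do not depend on the problem.

Cut $I$ into consecutive strips $L_1,B_1,\dots,L_5,B_5$. The *barriers* $B_1,\dots,B_5$ have duration $\delta_2$ and end at times $\frac14,\frac12,\frac34,1-\delta_1,1$. A *hole* is an interval of radius $w$. The first three barriers have one hole, at $0$. The last two have holes at $x_-=-N-1$ and at some $x_+>N+1$. Let $\mathcal T^+=[-R,R]\times I$ and $\mathcal T=\mathcal T^+\setminus B_5$.

Let $\mathcal S(I,z)$ be the event that the following two conditions hold.

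- **(S1)** In each of $L_2$ and $L_3$, the geodesics within $\mathcal T$ from hole to hole share a vertex. In $L_5$ the same holds for the two left holes, and for the two right holes.
- **(S2)** Every path within $\Delta/4$ of optimal for $F_1$ stays in $[-R+1,R-1]$ and passes through the holes at $0$ and $x_-$. The same holds for $F_2$, with $x_+$ in place of $x_-$.

Let $w_0$ be the first common vertex in $L_2$, and let $w_1,w_2$ be those in $L_5$. On $\mathcal S(I,z)$, the branch point lies after $B_2$ and before $B_4$.

**Lemma 6.5.** *The parameters and $R_*$ can be chosen so that the following holds. There is a set $\Gamma$ of configurations $\omega_{\mathcal T}$, of probability at least $c$ and not depending on the problem or on $(I,z)$, such that on $\Gamma$*
$$\mathbb P(\mathcal S(I,z)\mid\mathcal F_I,\omega_{\mathcal T})\ge c\Delta\Pi .$$

*Proof.* For one of the ten strips, let $\mathcal U(C)$ be the low event that its paths have weight at most $C+|x|-Kd$, with $K=2N+30$. We impose an event in each strip, choosing constants in the following order. Each choice is uniform in the later ones.

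1. In $L_2,L_3,L_4$ require $\mathcal U(C_1)$. Also require weight at least $-C_1$ between any two points of $[-1,1]$ in $L_2$ and $L_3$, and from any point of $[-1,1]$ to $x_-$ in $L_4$. For large $C_1$ these events are likely.
2. In $L_5$ and the barriers we shall require $\mathcal U(1)$, and weight at least $-1$ from the center of each hole to itself. Choose $x_+$ so large that, from any point of the hole of $B_3$, the best continuation for $F_1$ through $x_+$ is worse by at least $2$ than the best one through $x_-$. This is possible because $K>N+4$. Put $R_*=x_++1$. In $L_4$ require weight at least $-C_2$ from $0$ to $x_+$, with $C_2$ large.
3. In $L_1$ require weight at least $M$ from $0$ to $0$. Take $M$ so large that the route through the centers of the holes at $0$ and $x_+$ has value at least $N+1$ for both endpoints. This has probability at least $c$ by Proposition 5.3(d). Also require $\mathcal U(C_3)$, with $C_3$ so large that half of this probability remains.
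4. Choose $R$ so that the upper bounds confine to $[-R+1,R-1]$ all paths in steps 1–3, and all paths through the holes with value above $N$. The lower bounds can now be imposed on paths within $\mathcal T^+$. Choose $R'$ so that paths which visit $\mathcal T^+$ and leave $[-R',R']$ have value at most $N$. Choose $M'$ so that the same is true of paths in $[-R',R']$ that have weight at most $-M'$ in one of the strips.
5. Choose $\delta_1$ so small that, with probability near one, $L_5$ satisfies step 2 and its paths in $[-R',R']$ that move by $\frac12$ have weight at most $-M'$. For this take $\delta_1$ to be the time unit of a much smaller tame scale, and use Lemma 5.2 and Proposition 5.3(c).
6. Choose $w$ by Corollary 5.5(b) so that (S1) is likely, and require (S1).
7. Call the middle half of a hole, over the duration of its barrier, a *tube*. Choose $\delta_2$ as in step 5, so that in each barrier the following have probability at least $0.99$: the low event $\mathcal U'$ that $\mathcal U(1)$ holds and paths in $[-R',R']$ that move by $w/2$ have weight at most $-M'$; and the lower bounds of step 2 within the tubes. Require also that crossings in $[-R',R']$ which avoid the tubes have weight at most $-M'$. This last event is decreasing, does not involve the tubes, and has probability at least $c$ by Proposition 5.3(d). By Harris' inequality given the tubes, all these hold together with probability at least $c$.

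In $B_5$ we leave the weights $\omega^-$ of the left tube free. We drop its lower bound, and replace $\mathcal U'$ by two conditions on the other weights:

- $\mathcal U'$ has conditional probability at least $\frac34$;
- with conditional probability at least $c$, all crossings within the left hole have weight at most $-M'$.

Both conditions are decreasing, and the second does not involve the right tube. So Harris' inequality again gives probability at least $c$.

Let $\mathcal H$ be the intersection of the ten events. It has probability at least $c$, does not involve $f,g_i$ or $\omega^-$, and is decreasing in the weights outside $\mathcal T^+$. Let $\Gamma=\{\mathbb P(\mathcal H\mid\omega_{\mathcal T})\ge\mathbb P(\mathcal H)/2\}$.

Let $\mathcal A$ be the event that all paths avoiding $\mathcal T^+$ have value at most $N$ for both endpoints. It is decreasing, does not involve $\mathcal T^+$, and has conditional probability at least $\Pi$. Thus $\mathbb P(\mathcal A\cap\mathcal H\mid\mathcal F_I,\omega_{\mathcal T})\ge c\Pi$ on $\Gamma$.

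On $\mathcal A\cap\mathcal H\cap\mathcal U'$, every path of value above $N$ passes through the holes and uses the same side in $B_4$ and $B_5$. Let $F_i^\mp$ be the best values among such paths on the left and on the right. Fix all weights except $\omega^-$, with $\mathcal A\cap\mathcal H$ in force. Then $F_1^+\ge N+1$ is fixed, and $\Psi(u)=\mathbb P(\mathcal U',F_1^-\le F_1^++u)$ is log-concave. Moreover:

- $\Psi(0)\ge c$, by closing the left hole;
- $\Psi(1)\le\frac14$, by step 2;
- $\Psi(C)\ge\frac34$, by the upper bounds.

So $\Psi'\ge c$ on $[0,1]$. With probability at least $c\Delta$, therefore, $\mathcal U'$ holds and $F_1^--F_1^+\in[\Delta/3,2\Delta/3]$. Since $g_2-g_1$ increases by at least $\Delta$ between the holes, we also get $F_2^+-F_2^-\ge\Delta/3$. This gives (S2). ∎

### 6.4. Proof of Proposition 6.1

In any configuration, $\mathcal S(I,z)$ holds for at most $2R+1$ pairs of a given level.

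*Proof of (6.2).* Suppose the event in (6.2) has probability at least $2\eta$ along a subsequence. By Lemma 6.4, (6.6) and Lemma 6.5, there are arbitrarily many $j$ for which $t_*$ lies in the second half of the first block of level $j$ with probability at least $c$. These events are disjoint, a contradiction.

*A martingale.* Now use the random offset. Let $\mathcal G_j$ be generated by the offset, $I_j$ and $\mathcal F_{I_j}$. These $\sigma$-fields increase with $j$. Put $\chi_j=(q_{I_j}/p_{I_j})\wedge C_*$. By Lemma 6.2(b), the measures $\mathbb Q$ and $\chi_j\mathbb P(\,\cdot\,;t_*>0)$ differ on $\mathcal G_j$ by $o(1)$ in total variation. So $(\chi_j)$ is asymptotically a bounded martingale. Along a subsequence on which its second moments converge,
$$\lim_{j\to\infty}\ \sup_{j'>j}\ \limsup_{\epsilon\to0}\ \mathbb E\big[|\chi_{j'}-\chi_j|;\,t_*>0\big]=0.\tag{6.7}$$

*Locality.* Fix two problems, $\eta>0$, and a large $j$ from Lemma 6.4. Only boundedly many pairs $(I,z)$ matter. So by (6.6) we may discard those with $\Delta<\Delta_0$, for a small $\Delta_0>0$.

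Let $I'\subset I$ be a block of level $j'$ lying between $L_2$ and $L_5$. Call the configuration outside $I'$ *stable* if, for every $\rho$-quiet filling of $I'$, dislocated or not, the $i$-th geodesic passes through $w_0$ and $w_i$ and stays in $\mathcal T$ between them.

Take $\rho$ small and then $j'$ large. On $\mathcal S(I,z)$, the configuration outside $I_{j'}$ is then stable, except with arbitrarily small probability. Indeed, the profiles are equicontinuous in space and time. So the parts of a new geodesic before and after $I'$ each extend to a path of the old configuration that is within $\Delta_0/4$ of optimal. Now (S2) and (S1) apply.

Let $p^*$ be the probability of the $\rho$-quiet fillings for which the geodesics within $\mathcal T$ from $w_0$ to $w_1,w_2$ branch in $I'$. Let $q^*$ be the mass of the $\rho$-quiet dislocated fillings for which they branch at the dislocation. Both are functions of $I'$ and the weights in $\mathcal T\setminus I'$, and neither depends on the problem.

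On a stable configuration, $p_{I'}-p^*$ and $q_{I'}-q^*$ count only fillings that are not quiet. Their total mass tends to $0$ as $j'\to\infty$, by Lemmas 5.2 and 6.2(c). On $\mathcal S(I,z)$, the block $I_{j'}$ is itself determined by $\omega_{\mathcal T}$. So $\chi^*=(q^*/p^*)\wedge C_*$ is a function of $\omega_{\mathcal T}$, and
$$\sum_{I,z}\mathbb E\big[|\chi_{j'}-\chi^*(\omega_{\mathcal T})|;\,\mathcal S(I,z)\big]$$
can be made arbitrarily small.

*Conclusion.* By (6.7), if $j$ was chosen large, the last sum remains small with $\chi_j$ in place of $\chi_{j'}$. On $\mathcal S(I,z)$ we have $\chi_j=(q_I/p_I)\wedge C_*$, which is $\mathcal F_I$-measurable. By Lemma 6.5 and (6.6), the sum is therefore at least
$$c\int_\Gamma\mathbb P(d\gamma)\sum_{I,z}\mathbb E\big[\,|(q_I/p_I)\wedge C_*-\chi^*(\gamma)|;\,\mathcal E(I,z)\big],$$
where $c$ does not depend on $j$. Add the two problems and choose $\gamma$. We obtain one number that is within $O(\eta)$ of $\chi_j$ in $L^1(\mathbb P(\,\cdot\,;t_*>\delta))$, in both problems. The event $\{0<t_*\le\delta\}$ has small probability by (6.2).

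Together with (6.3), this proves (6.1) along a further subsequence, with the same $\chi$ for any two problems. Take one of them to be a fixed problem whose coalescence probability is bounded below. One exists, by Lemma 5.4 with $y-x$ small. It determines $\chi$ for all the others. ∎

## 7. Brownian invariance

Let $\mathcal L$ now denote a subsequential limit along tame scales. It is continuous and stationary, has independent increments in time, and satisfies the metric composition law.

**Proposition 7.1.** *There is $k>0$ with the following property. Let $B$ be an independent two-sided Brownian motion of variance $2k$ and any drift $\theta$, and put $H(x)=\max_z\{B(z)+\mathcal L(z,0;x,t)\}$. Then $H-H(0)$ has the law of $B$, and $\mathbb EH(0)=t\mathsf v(\theta)$. Moreover $\mathsf v(\theta)=\theta^2/2$.*

*Proof.* By (6.2), either the geodesics to $x$ and $y$ agree for a macroscopic time, or their roots are macroscopically apart. Apply Corollary 5.5. In the first case $h_n(x)$ and $h_n(y)$ move together along $\mathcal I(h_0)$. In the second, the left one finishes moving before the right one starts. Hence, in probability,
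$$A_{x,y}=\tfrac12\theta_0^2\operatorname{sgn}(y-x)\mathbf 1\{t_*>0\}+o(1).$$
With $k=\theta_0^2/2-\chi$, equations (6.4) and (6.1) give
$$\mathbb E[Y\phi]=\sum_i\int_{x_1}^{x_2}\operatorname{sgn}(y_i-x)\,\mathbb E\Big[\partial_i\phi\,\big(k\mathbf 1\{Z_x=Z_{y_i}\}+\beta\mathbf 1\{Z_x\ne Z_{y_i}\}\big)\Big]dx+o(1).$$

Suppose $k\le0$. Take $\beta=\theta=0$, and let $\phi$ be an odd increasing function of $Y$. We find that the limit of $\mathsf h_1^0$ is constant in space. By (5.2), its values at distant points are asymptotically independent. So it is deterministic, contrary to Proposition 5.3(a).

Thus $k>0$, and we may take $\beta=k$. The indicators then add up to one. The display becomes Stein's characterization of Gaussian increments with the covariance of $B$.

It follows that $\mathbb EH(0)$ is linear in $t$. It is at least $\mathbb E\mathsf h_t^\theta(0)$, and at most $C/\delta+\mathbb E\max_\pm\mathsf h_t^{\theta\pm\delta}(0)$. Letting $t\to\infty$ in (5.1) and then $\delta\to0$ identifies its rate as $\mathsf v(\theta)$.

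For small $t$, Lemma 5.2 lets us restrict the maximum defining $H(0)$ to $|z|\le t^\alpha$, at a cost $O(t^{10})$ in mean. By the Cameron–Martin formula, the $l$-th derivative in $\theta$ of the restricted mean is $O(t^{\alpha l/2})$. This is $o(t)$ for large $l$. So the $l$-th differences of $\mathsf v$ vanish, and $\mathsf v$ is a polynomial.

Next we show that $\mathsf v''(0)>0$. Let $\iota(z)$ be $z$ clipped to $[-1,1]$. Write the driftless motion as $\zeta\iota+B'$, with $\zeta$ Gaussian and independent of $B'$. Given $B'$ and $\mathcal L$, the value $H(0)=\Upsilon(\zeta)$ is a convex, non-affine function of $\zeta$. Since $\iota$ is $1$-Lipschitz, the values of $H(0)$ for drifts $\theta$ and $-\theta$ sum to at least $\Upsilon(\zeta+\theta)+\Upsilon(\zeta-\theta)$. Hence $t\nabla_\theta\mathsf v(0)\ge\mathbb E\nabla_\theta\Upsilon(\zeta)\ge c\theta^2$ for small $\theta$.

This applies to every tame limit. If $\mathsf v$ had degree $2l>2$, then Lemma 5.1 and a diagonal argument would produce the tame limit $\theta^{2l}/2$, whose second derivative vanishes at $0$. So $\mathsf v$ is quadratic, and its normalization gives $\theta^2/2$. ∎

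## 8. Identification of the limit

Rescale height and space so that $k=1$ and $\mathsf v(\theta)=\theta^2/4$.

**Proposition 8.1.** *$\mathcal L$ is the directed landscape.*

We use two external results. The first is [DZ, Theorem 1.2]. It implies that a continuous field with independent increments and metric composition is the directed landscape, provided that over each time interval it evolves every finitely supported profile with the law of the KPZ fixed point. Here a profile equals $-\infty$ off its support.

The second is the path integral formula [MQR, §4.1 and Proposition 4.3]; see also [QR, §1.1]. Let $\mathfrak h_r$ be the KPZ fixed point started from a profile $f$ with finite support in $[-a,a]$. Let $\nu$ be the law of Brownian motion of variance $2$ with Lebesgue-distributed height. For $g$ supported in $[-L,L]$, say that $B$ *hits* $g$ if $\max(B+g)>0$. Let $P_g^L$ be the $\nu$-distribution of $(B(-L),B(L))$ on this event. Then $\Lambda_r(g):=\mathbb P(\mathfrak h_r+g\le0)$ equals $\mathbf D(P_g^L)$, where
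$$\mathbf D(P)=\sum_{l\ge0}\frac{(-1)^l}{l!}\int\det\big[\mathbf K_r^L(y_i',y_j)\big]_{i,j\le l}\prod_{i\le l}P(dy_i,dy_i').\tag{8.1}$$
The kernel $\mathbf K_r^L(y',y)$ is the $\nu$-integral of
$$\mathbf S_{r,-L-a}(B(-a)-y')\,\mathbf S_{r,-L-a}(B(a)-y)$$
over the paths that meet the hypograph of $f$, and
$$\mathbf S_{r,x}(z)=r^{-1/3}e^{2x^3/3r^2-zx/r}\mathrm{Ai}(-r^{-1/3}z+r^{-4/3}x^2).$$
It follows that
$$\partial_r\mathbf K_r^L=-\tfrac13(\partial_y^3+\partial_{y'}^3)\mathbf K_r^L,\qquad\mathbf K_r^L=e^{\partial_y^2+\partial_{y'}^2}\mathbf K_r^{L+1}.\tag{8.2}$$
For large $\gamma$, the kernel and its derivatives are $O(e^{-\gamma(y+y')})$, locally uniformly in $r>0$. By Hadamard's inequality, $\mathbf D$ is entire in the norm $|P|_\gamma=\int e^{-\gamma(y+y')}d|P|$. So the formula extends from finitely supported $g$ to $g$ that is continuous on an interval.

**Lemma 8.2.** *Let $g\le M$ be supported in $[-L+1,L-1]$. Let $g'$ be the restriction to $[-L,L]$ of $\max_x\{\mathcal L(\cdot,0;x,t)+g(x)\}$. Then, uniformly in $g$ and locally uniformly in $r>0$,*
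$$\mathbb E\Lambda_r(g')=\Lambda_{r+t}(g)+o(t).$$

*Proof. Locality.* Put $w=t^{2/3-0.03}$ and $\eta=t^{1/3-0.02}$. Since $\mathsf v$ is quadratic, in the proof of Lemma 5.2 we may take $K_i=t_i^{-1/3}$ while $t_i\ge t^{1/\alpha}$. The lemma then holds, as $\epsilon\to0$, with $K=t^{-1/3}$.

Combine this with the Brownian modulus of continuity. Outside an event of superpolynomially small probability, $|H-B|\le3\eta$ on our window, and $H(x)$ is determined by $B$ and the weights within distance $w$ of $x$. In particular, $B$ hits $g'$ exactly when $H$ hits $g$. Disjoint regions of weights are independent before the limit. The exponential tails in Lemma 5.2 make the exceptional event contribute $O(t^{10})$ to each quantity below, and we omit such terms.

*The mean.* Let $X_\pm=H(0)-B(\mp1)$. The analogous pairs at $-2,0,2$ are independent. The increments $H(2)-H(0)$ and $H(0)-H(-2)$ are also independent. Therefore the mixed cumulants of $X_+$ and $X_-$ vanish.

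A drift $\theta$ on $[-1,1]$ is a tilt by $e^{\theta(X_+-X_-)/2}$. By Proposition 7.1 it gives $X_\pm$ the mean $\pm\theta+t\theta^2/4$. So the first three cumulants of $X_\pm$ are $0,2,2t$, up to $o(t)$. Each $X_\pm$ is a Gaussian plus an independent term of size $O(\eta)$, and $\eta^4=o(t)$. Taylor's formula and (8.2) give, for independent copies of $X_+$ and $X_-$,
$$\mathbb E\,\mathbf K_{r+t}^{L+1}(y'+X_+,y+X_-)=\mathbf K_r^L(y',y)+o(t)e^{-\gamma(y+y')}.$$
Invariance of $\nu$ says that $P_g^{L+1}$ is the convolution of $\bar P=\mathbb EP_{g'}^L$ with the laws of $X_-$ and $X_+$. Substituting into (8.1) gives
$$\mathbf D(\bar P)=\Lambda_{r+t}(g)+o(t).$$

*The fluctuations.* It remains to show that $\mathbb E\mathbf D(P^L_{g'})=\mathbf D(\bar P)+o(t)$. We may restrict endpoints to $[-\log^{2/3}(1/t),\log^2(1/t)]$. After this, all paths together have $|\cdot|_\gamma$-mass $t^{-o(1)}$.

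Since $P_{g-3\eta}^L\le P^L_{g'}\le P^L_{g+3\eta}$, we have $|P^L_{g'}-\bar P|_\gamma\le C\eta$. So in the Taylor expansion of $\mathbf D$ at $\bar P$, only the terms of order $2$ and $3$ need attention. Their kernels are antisymmetric in the right endpoints. Expand the centered moments in terms of the measures of paths that do not hit. It then suffices to prove, for $l=2,3$ and every kernel $\mathbf W=O(t^{-o(1)})$ with this antisymmetry, that
$$\int\mathbf W\,\Xi\,d\nu^{\otimes l}=O(t^{1.1}),\qquad\Xi=\mathbb P(\text{no }B_i\text{ hits }g')-\prod_i\mathbb P(B_i\text{ does not hit }g').\tag{8.3}$$

Call $x$ a *contact point* of $B_i$ if $B_i(x)+g(x)\ge-3\eta$. By locality, $\Xi$ vanishes unless every $B_i+g\le3\eta$ and two of the paths have contact points within $3w$ of each other.

Suppose two paths meet at a point more than $2w$ from all contact points, and exchange them to the right of it. The first probability in $\Xi$ depends only on $\max_iB_i$. Each factor of the product splits into a left and a right factor. So $\Xi$ is unchanged, while $\mathbf W$ changes sign.

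Among the intervals of the grid $w\mathbb Z$ that are more than $2w$ from all contact points, take the first that contains a meeting, and exchange at the first meeting in it. The interval depends only on the unordered collection of paths. So this map is a $\nu^{\otimes l}$-preserving involution, and these configurations cancel in (8.3).

In the remaining configurations, paths meet only within $3w$ of a contact point, and two of them, say $B_1,B_2$, have close contact points. Put $S=(B_1+B_2)/2$ and $S'=(B_1-B_2)/2$. They are independent, with Lebesgue heights. Then $|\max(S+g)|\le C\eta$, which has measure $O(\eta)$.

Let $\mathcal N$ be the $3w$-neighbourhood of the points where $S+g$ is within $C\eta$ of its maximum. If $l=3$, add the same set for $B_3$. Then $S'$ vanishes only on $\mathcal N$, and $|S'|\le C\eta$ somewhere on $\mathcal N$.

We claim that, except with probability $O(t^{10})$, the set $\mathcal N$ is covered by boundedly many intervals of length $w'=\eta^2t^{-0.01}$. Take every third interval of the grid $w'\mathbb Z$. Split off from $S$ independent Gaussian multiples of disjointly supported trapezoids that equal one on these intervals. Given the remainder, the maxima of $S+g$ over the intervals are independent Gaussians of variance $\asymp w'$. Condition on the $(i+1)$-th largest and on which ones exceed it. Discarding Gaussian values beyond $\log(1/t)$ standard deviations, each of those is within $C\eta$ of it with probability at most $C\eta\log(1/t)/\sqrt{w'}$. A large fixed $i$ proves the claim.

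Put $\eta'=\eta t^{-0.01}$, which bounds the oscillation of $S'$ on these intervals. Consider the first and the last of them on which $|S'|\le C\eta$ somewhere. At their outer ends $|S'|\le C\eta'$. From there $S'$ avoids zero up to $-L$ and $L$ respectively, over distances of at least $\frac12$. This has measure $O(\eta'^3)$: one factor for the height, and one for each side by the reflection principle. So the integral in (8.3) is at most $t^{-o(1)}\eta\eta'^3=O(t^{1.1})$. ∎

*Proof of Proposition 8.1.* Let $f$ and $g$ be finitely supported. Evolve $g$ backwards through $[0,T]$ in steps of length $t$, restricting to $[-L+1,L-1]$ after each step. Stop if the profile exceeds $M$. Restriction can only increase $\Lambda$. By Lemma 8.2, the final profile $\tilde g$ satisfies
$$\mathbb E\Lambda_r(\tilde g)\ge\Lambda_{r+T}(g)-\mathbb P(\text{stop})-o(1).$$
Let $t\to0$, then $M,L\to\infty$, then $r\to0$. Since $g$ can be shifted by constants, we find that $\max(f+\mathcal L(\cdot,0;\cdot,T)+g)$ is stochastically at most the same quantity for the directed landscape.

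By monotone limits, this also holds when $g$ is a Brownian path $B$ of variance $2$. Averaged over $B$, both sides have mean $\mathbb E\max(f+B)$. For $\mathcal L$ this is the backward form of Proposition 7.1. For the landscape it follows from Brownian invariance [MQR]: the mean height is linear in $T$ and scales as $T^{1/3}$, so it is zero.

Hence the two laws agree for almost every $B$. Up to constants, such paths approximate every finitely supported $g$, so by continuity and (5.2) the laws agree for these $g$ too. Thus $\mathcal L$ has KPZ fixed point marginals, and [DZ] applies. ∎

## 9. Proofs of the main results

*Proof of Theorems 2.1 and 2.3.* Consider the scales $\epsilon=2^{-i}\epsilon_0$. By Lemma 4.5, $D(\epsilon)\epsilon^{-11}\to\infty$. A scale at which this quantity sets a record is $11$-tame, so there are arbitrarily small $11$-tame scales.

By Proposition 7.1, $D(\epsilon)/D(\epsilon/2)\to4$ along $11$-tame scales. So if $\epsilon$ is small and $11$-tame, then so is $\epsilon/2$. By induction all small scales are $11$-tame. Hence $D(\epsilon)=\epsilon^{2+o(1)}$, $n_\epsilon=\epsilon^{-3+o(1)}$, $n_{\epsilon/2}/n_\epsilon\to8$, and $\mathsf v\to\theta^2/2$. Legendre duality gives Theorem 2.3.

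Given $n$, choose $\epsilon$ with $n_\epsilon\le n<9n_\epsilon$. By Propositions 5.3 and 8.1, every subsequence has a further subsequence whose limit is a directed landscape, up to scale factors for height and space. By compactness these factors are bounded above and below. Choose $a_n\asymp\epsilon^{-1}$ and $b_n\asymp\epsilon^{-2}$ so as to minimize, up to $o(1)$, the distance in law to the directed landscape. ∎

*Proof of Corollary 2.2.* The landscape at $(0,0;0,1)$ has the GUE Tracy–Widom law [DOV]. The upper tails are uniformly exponential by (5.1). The lower tails are uniformly exponential by Lemma 3.1(a) and tightness. ∎

*Proof of Theorem 2.4.* Use the units of Theorem 2.1. Let $u_-,u_+$ be the north-west and south-east corners of the box, and let $w_\pm=(\pm R,1)$.

In the directed landscape, geodesics from points within $O(\delta)$ of the origin to $w_-$ and $w_+$ share a segment, with probability tending to one as $\delta\to0$ [BGH; DSV, §3]. On that event the lattice geodesics $\pi_\pm$ from $u_\pm$ to $w_\pm$ are within $o(1)$ of each other during a time interval. A path that follows $\pi_-$, switches to $\pi_+$ for part of this interval and then returns is nearly optimal. By Corollary 5.5, $\pi_-$ and $\pi_+$ meet whp.

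When they meet, $G_{u_+,w}-G_{u_-,w}$ has the same value at $w=w_-$ and $w=w_+$. This difference is a sum of increments along any down-right path from $u_-$ to $u_+$, and each increment is monotone in $w$ by the Crossing Lemma. So no increment in the box depends on $w\in[w_-,w_+]$.

Theorem 2.3 holds in every direction, so $\mathfrak g$ is strictly concave. Hence the roots of the backward flat geodesics of slope $\theta_0$ have direction $(s,1)$, and the increments of that profile converge to $B$. By Fatou's lemma, $B$ satisfies Lemma 4.2. Also $B(u,0)=\max_w\{G_{u,w}+B(w+e_2,0)\}$, with $w$ ranging over row $n$. By (4.2) and (5.2), the maximizers lie in $[w_-,w_+]$ with probability near one when $R$ is large. This proves the first assertion. Geodesics are determined by the increments, which gives the second.

Finally, apply the first assertion with $Tn$ in place of $n$, noting that $b_{Tn}/b_n\asymp T^{2/3}$ for large $n$. On a fixed compact set, the rescaled $B$ agrees with the increments of $-G_{\cdot,v_{Tn}}$ with probability near one when $T$ is large. These converge to the increments of a parabolic Airy$_2$ process on a window of size $O(T^{-2/3})$, rescaled diffusively. As $T\to\infty$ they become Brownian, by [BBS, Theorem 2.2]. ∎

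## Appendix A. Queues

A row is a queue with arrival times $h(x)$, service times $\omega_x$ and departure times $\mathsf Th(x)=\omega_x+\mathsf Th(x-1)\vee h(x)$. The curve $\mathcal I(h)$ inserts one extra customer at time $\sigma$. Throughout this appendix we condition on all other rows. Sums over sites converge, because a geodesic makes a long horizontal run only with exponentially small probability.

*Proof of Proposition 4.1.* We compare inserting a departure, $\mathcal I(\mathsf Th)$, with inserting an arrival, $\mathsf T\mathcal I(h)$. Fix $z$. Put $d=\mathsf Th(z-1)$, and let $i=(h(z)-d)^+$ be the idle time.

For $b_1\ge-i$ and $b_2\ge0$, define a profile $\Sigma_z(b_1,b_2)$ as follows.

- To the left of $z$ it equals $\mathsf Th$.
- At $z$ it equals $d+i+b_1$, and at $z+1$ it equals $d+i+b_1^++b_2$.
- For $x>z+1$ it follows the queueing recursion with arrivals $h(x-1)$ and fresh services.

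For $b_1\ge0$, this is the output of the dislocated row.

Let $\omega,\omega'$ be two further independent services. In the coordinates $(b_1,b_2)$, the following identities hold in law.

- The piece of $\mathcal I(\mathsf Th)$ that moves coordinate $z$ is $(-i,\omega)\to(0,\omega)\to(\omega,0)$.
- The piece of $\mathsf T\mathcal I(h)$ that moves arrival $z$ is $(\omega-i,\omega')\to(\omega,\omega')$.

Let $\Gamma_z$ be the segment $(-i,\omega')\to(\omega-i,\omega')$ in $\Sigma_z$. It raises from $0$ to $\omega$ the service time of a customer inserted just after $z-1$. So $\Gamma_{z+1}$ has the law of the segment $(\omega,0)\to(\omega,\omega')$ in $\Sigma_z$.

Take the first piece minus the second, and add $\Gamma_{z+1}-\Gamma_z$, which telescopes in $z$. In the mean of $\int\Phi\,dF$, the parts with $b_1<0$ cancel. The segment $(0,\omega')\to(0,\omega)$ contributes zero by symmetry, so we may add it. What remains is the loop
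$$(0,\omega)\to(\omega,0)\to(\omega,\omega')\to(0,\omega')\to(0,\omega).$$
Its winding number at $(b_1,b_2)$ is $\mathbf 1\{b_1<\omega,\,b_2<\omega'\}-\mathbf 1\{b_1+b_2<\omega\}$, whose mean is $\kappa$. By Green's formula,
$$\mathbb E(J_t-J_{t-1})=\sum_z\iint\kappa\ \mathbb E\big[\partial_{b_1}\Phi\,\partial_{b_2}F-\partial_{b_2}\Phi\,\partial_{b_1}F\big]\,db_1db_2 .$$
The derivative of a passage time in a weight indicates whether the geodesic uses that weight. A geodesic that uses $b_2$ also uses $b_1$. So for $\Phi=h_n(y)$, the bracket is nonzero exactly when the two geodesics branch at $z$. By the order of geodesics it then equals $-\operatorname{sgn}(y-x)$. The chain rule completes the proof. ∎

Let $x<y$, and regard $F_1=h_n(x)$ and $F_2=h_n(y)$ as functions $F_i(h)=\max(h+g_i)$ of the profile at time $t$. Put $\mathsf d=F_1(h)-F_1(\tau h)$.

**Lemma A.1.** *There are $a,C>0$ and functionals $\Theta_t$ with the following properties. Given the other rows, the $\mathbb Q_{x,y}$-mass of the rows in $(r,t]$ is at most $C\,\mathbb E[\Theta_t(h_t)-\Theta_r(h_r)]$. Also $0\le\Theta_t(h)\le a(\mathsf d+a)$. Over the profiles between $\tau h-a$ and $h$:*

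- *if $F_2-F_1$ is constant, then $\Theta_t(h)=0$;*
- *if all maximizers for $F_1$ are strictly to the left of all those for $F_2$, then $\Theta_t(h)=a\mathsf d+a^2/2$.*

*Proof.* Apply Proposition 4.1, with $F=F_1$ and $\Phi=F_2-F_1$, also to the weights $\omega+a$ and profiles $h(z)+az$. In the original coordinates, the curve becomes a curve $\mathcal I_a(h)$ from $\tau h-a$ to $h$. The measure becomes a measure $\mathbb Q^a$, in which the inputs to the right of the dislocation are lowered by a further $a$. Its density is $\kappa_a=\bar\mu(b_1)\bar\mu(b_2)-\bar\mu(a+b_1+b_2)\ge0$, on $b_1,b_2\ge-a$.

Geodesics that branch at the dislocation do not use the lowered inputs, so they still branch there. By (A1), for large $a$ and $b_1,b_2\ge0$,
$$\kappa_a-\kappa\ge\tfrac12\bar\mu(b_1+b_2)\ge c\kappa.$$
So in each row, the mass of $\mathbb Q^a$ is at least $1+c$ times that of $\mathbb Q$.

Let $\Theta_t(h)$ be the integral of $\Phi\,dF_1$ along $\mathcal I(h)$, back along $\mathcal I_a(h)$, and along the segment from $\tau h-a$ to $\tau h$. The segment contributes $a\Phi(\tau h)$. By translation invariance of the strip, this has the same mean at times $r$ and $t$. Hence $\mathbb E[\Theta_t-\Theta_r]$ is the difference of the two masses, which proves the first claim.

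For the bounds, compare the two sides of the loop at equal values $u$ of $F_1$. On either curve, the coordinate being moved is the first $z$ with $h(z)+g_1(z)\ge u$. If $u>F_1(\tau h)$, the two profiles agree up to $z$ and differ by $a$ beyond it. So the values of $F_2$ differ by an amount in $[0,a]$. If $u\le F_1(\tau h)$, then $z$ is not to the right of the maximizer for $F_1(\tau h)$. Since $g_2-g_1$ is nondecreasing, $\Phi$ lies in $[\Phi(\tau h)-a,\Phi(\tau h)]$ on $\mathcal I_a(h)$. Integrating over $u$ gives the bounds.

The first special case is clear. In the second, $F_2$ keeps its initial value on each curve while $F_1$ moves, so $\Theta_t=\frac12(\mathsf d+a)^2-\frac12\mathsf d^2$. ∎

The lower bound on the variance comes from deleting a customer.

**Lemma A.2.** $\operatorname{Var}S_{y+1}-\operatorname{Var}S_y\ge c\,\mathrm{co}_n(y)$ *for $y\ge1$.*

*Proof.* Subtract $\theta$ from the weights and $\theta x$ from the profiles, so that $h_0=0$. Let $\mathcal D(h)$ be the curve from $h$ to $\tau^{-1}h$ that moves the coordinates one at a time, from right to left. With $F_1=h_n(0)$ and $F_2=h_n(y)$, we integrate $(F_2-F_1)\,dF_1$. Along $\mathcal D(h_0)$ the integral is zero. Along $\mathcal D(h_n)$ its mean is $\frac12(\operatorname{Var}S_{y+1}-\operatorname{Var}S_y)$.

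Consider row $t$ with input $h$. Define $\Sigma'_z(\sigma,\sigma')$ to equal $\mathsf Th$ to the left of $z$, and $\sigma$ at $z$. For $x>z$ it follows the recursion with arrivals $h(x+1)$ and services $\omega_{x+1}$, the server becoming free at time $\sigma'$. Put
$$e=\mathsf Th(z),\qquad e'=\mathsf Th(z+1),\qquad e''=\omega_{z+1}+\mathsf Th(z-1)\vee h(z+1).$$
The $z$-th piece of $\mathcal D(\mathsf Th)$ is $(e,e')\to(e',e')$. The $z$-th piece of $\mathsf T\mathcal D(h)$ runs along the diagonal, and has the same mean integral as $(e,e)\to(e'',e'')$. The segment $(e,e)\to(e,e')$ for the site $z-1$ is the segment $(e'',e'')\to(e',e')$ for the site $z$.

After telescoping, we are left with the triangle $(e,e)\to(e,e')\to(e',e')\to(e,e)$. It is clockwise for either sign of $e'-e$. By Green's formula and the order of geodesics,
$$\tfrac12(\operatorname{Var}S_{y+1}-\operatorname{Var}S_y)=\sum_{z,t}\mathbb E\,\mathrm{Area}\{(\sigma,\sigma')\text{ in the triangle}:F_1\text{ uses }\sigma,\ F_2\text{ uses }\sigma'\}.$$

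Now take an ordinary configuration whose profile after row $t$ is $\tau^{-1}\mathsf Th$, and whose branch point is $(z,t)$. The probabilities of these events sum to $\mathrm{co}_n(y)$. The profile $\Sigma'_z(e',e')$ agrees with $\tau^{-1}\mathsf Th$ from $z$ on, and exceeds it by at most $\theta$ to the left of $z$.

Let $\sigma-e'\in(\theta,\theta+1)$ and $\sigma'-\sigma\in(x_0,x_0+1)$. Raise $\omega_{z+1,t}$ by $\theta+x_0+2$. This leaves $\Sigma_z'$ unchanged and puts $(\sigma,\sigma')$ in the triangle. If $t<n$, also raise $\omega_{z,t+1}$ by $\sigma'-\sigma$. Paths through $\sigma$ or $\sigma'$ then gain $\sigma'-e'$, and all other paths gain less. So $F_1$ uses $\sigma$ and $F_2$ uses $\sigma'$; for $t=n$ this is immediate. By (A1), these shifts change probabilities by a bounded factor. ∎
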